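\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathsf Q}
\newcommand{\vv}{\mathsf v}
\newcommand{\dd}{\mathsf d}
\newcommand{\ee}{\mathsf e}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\Lie}{\mathcal L}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Classification of cylindrical $\kappa$-solutions]{Classification of asymptotically cylindrical $\kappa$-solutions of Ricci flow}
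\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the $\kappa$-solutions of the Ricci flow whose tangent flow at $-\infty$ is a round cylinder $\R^k\times S^{n-k}$, for all $n$ and $k$ and with no symmetry assumption. Such a solution is determined by the asymptotic invariant $\Q$ of Bamler and Lai together with the limit at $-\infty$ of its maximal scalar curvature, and we find all pairs that occur. Up to a Euclidean factor, the solution is a round sphere, an ancient oval, the Bryant soliton or a flying wing. As a consequence, we obtain the classification of all four-dimensional $\kappa$-solutions conjectured by Haslhofer.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Ancient solutions describe the Ricci flow near its singularities, and a theory of surgery needs a list of them. The basic class was singled out by Perelman \cite{Per}. We begin with two definitions.

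\begin{defn}[$\kappa$-solution]
A $\kappa$-solution is a complete nonflat ancient Ricci flow $(M^n,g(t))$ with nonnegative curvature operator, which is $\kappa$-noncollapsed at all scales and has bounded curvature on compact time intervals. We always extend it to its maximal time interval.
\end{defn}

\begin{defn}[cylindrical solutions and ancient ovals]
Fix $1\le k\le n-2$. An ancient flow is \emph{cylindrical} if, for some point $q$, the manifolds $(M,|t|^{-1}g(t),q)$ converge smoothly to the round cylinder $\R^k\times S^{n-k}$ as $t\to-\infty$. An \emph{ancient oval} is a compact cylindrical $\kappa$-solution.
\end{defn}

A $\kappa$-solution is cylindrical exactly when the cylinder is its tangent flow at $-\infty$, or equivalently its asymptotic soliton; see \cite[Theorem 1.10]{BL} and \cite{CMZ}.

Three-dimensional $\kappa$-solutions were classified by Brendle \cite{Bre} and by Angenent, Brendle, Daskalopoulos and Sesum \cite{ABDS,BDS}. In higher dimensions the case $k=1$ is settled by \cite{BN,BDNS,Heb}. For $k\ge2$ there are continuous families of examples: the flying wings of Lai \cite{Lai} and the ovals of Haslhofer \cite{Has}, which accompany the $O(2)\times O(3)$-invariant oval of Buttsworth \cite{But}. Haslhofer conjectured in \cite{Has} that these complete the list in dimension four. The steady solitons in his conjecture were recently classified by Fang \cite{F1,F2} and by Deng \cite{Deng}.

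For ovals with $k\geq 2$, Daskalopoulos, Du, Sesum and Zhao \cite{DDSZ} found the sharp asymptotics under $SO(k)\times SO(n-k+1)$ symmetry and left uniqueness to later work. Without symmetry, Bamler and Lai \cite{BL} attached to every cylindrical flow an invariant
\[
\Q=(\Q_1,\dots,\Q_k),\qquad 0\le \Q_1\le\dots\le \Q_k,
\]
which determines its expansion in the parabolic region to all orders in $1/\log|t|$. They realized every value of $\Q$ and classified the $\kappa$-solutions with $\Q=0$. The case $\Q\neq0$ is left open there.

For mean curvature flow the corresponding problem is solved. Uniqueness of ovals was proved in increasing generality in \cite{ADS,CDDHS,CDZ}, and all ancient asymptotically cylindrical flows were classified by Bamler and Lai \cite{BL1,BL2}.

\subsection{Main results}
By Hamilton's Harnack inequality, a $\kappa$-solution has a well defined \emph{speed}
\[
\vv=\lim_{t\to-\infty}\sup_M R(\cdot,t)^{1/2}\in[0,\infty).
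\]

\begin{theorem}[classification of cylindrical $\kappa$-solutions]\label{main}
Let $1\le k\le n-2$.
\begin{enumerate}
\item Two cylindrical $\kappa$-solutions with the same $\Q$ and the same $\vv$ are isometric after a translation in time.
\item A pair $(\Q,\vv)$ occurs if and only if $\vv\,\Q_1=0$.
\item Let $l$ be the number of vanishing entries of $\Q$. If $\vv=0$, the solution is the product of $\R^l$ with an ancient oval, or with a round sphere if $l=k$. If $\vv>0$, it is the product of $\R^{l-1}$ with a steady gradient soliton of positive Ricci curvature, which is the Bryant soliton if $l=k$.
\end{enumerate}
\end{theorem}

\begin{cor}[uniqueness of ancient ovals]\label{ovals}
Every ancient oval is one of the $\mathbb Z_2^k\times SO(n-k+1)$-invariant ovals of \cite{BL}. Up to isometry, time translation and parabolic rescaling, the ovals correspond bijectively to the points of the simplex $\{0<\Q_1\le\dots\le\Q_k=1\}$.
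\end{cor}

The uniqueness problem of \cite{DDSZ} concerns the vertex $\Q_1=\dots=\Q_k$ of this simplex. In dimension four we need no hypothesis on the tangent flow.

\begin{theorem}[classification of four-dimensional $\kappa$-solutions]\label{four}
Up to time translation and parabolic rescaling, the universal cover of a four-dimensional $\kappa$-solution is one of the following:
\begin{itemize}
\item the shrinking $S^4$, $\mathbb{CP}^2$, $\R\times S^3$ or $\R^2\times S^2$, or a product of two shrinking round two-spheres;
\item the Bryant soliton, the product of a line with the three-dimensional Bryant soliton, or a flying wing, of which there is exactly one for each value of $\vv\Q_2\in(0,\infty)$;
\item Perelman's oval, the product of a line with the three-dimensional Perelman oval, or a $\mathbb Z_2^2\times O(3)$-invariant oval with tangent flow $\R^2\times S^2$, of which there is exactly one for each value of $\Q_1/\Q_2\in(0,1]$.
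\end{itemize}
\end{theorem}

This is the list conjectured by Haslhofer, with the two families parametrized by their asymptotics.

Our starting point is \cite{BL}; the results we use are collected in Theorem \ref{BLthm}. They compare two solutions only in the parabolic region. The difficulty is that two Ricci flows have no common ambient space, and a priori no common gauge near their tips. We never construct such a gauge. We work with discontinuous maps which carry no information where a certain weight is large, and we halve the weight repeatedly. The argument requires neither symmetry nor sharp asymptotics in the intermediate and tip regions.

Several ideas come from elsewhere. The weights $R^E$ and the semi-local maximum principle are due to Bamler and Kleiner \cite{BK} in dimension three, where they rest on \cite{AC}. The use of $\Ric$ as a barrier, and the iteration of a local improvement, go back to Brendle; see \cite{Bre,BN}. An induction over thresholds appears in \cite{BL2}, and normalizing the unstable modes at one fixed time is the device of \cite{ADS,BDS}. The preservation of contracting maps by the harmonic map heat flow is taken from Lee--Tam \cite{LT} and Lee--Wan \cite{LW}. Fang \cite{F2} also evolves contracting maps, in both directions, to compare four-dimensional solitons.

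\subsection{Outline of the paper}
Section \ref{s:geo} collects the geometric preliminaries. In Section \ref{s:lin} we prove a vanishing theorem for the linearized flow and construct barriers, by induction on the number of Euclidean factors. In Section \ref{s:ext} we show that closeness of two flows on a fixed part of the parabolic region spreads outward with only polynomial loss.

Section \ref{s:spec} contains the spectral analysis of the difference of two flows. We apply it first to identify all blowdown limits, and then to prove uniqueness when $\Q_1>0$. In Section \ref{s:split} we show that vanishing entries of $\Q$ produce parallel or soliton vector fields. Section \ref{s:wing} proves uniqueness and existence of flying wings, and Section \ref{s:end} concludes. Appendix \ref{s:app} contains two local lemmas.

\section{Geometry of cylindrical $\kappa$-solutions}\label{s:geo}

In this section we fix notation, state the results of \cite{BL}, and bound the diameter when $\Q_1>0$.

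\subsection{Basic properties}
Put $m=n-k$, and let $g_S$ be the round metric on $S^m$ with $\Ric=\frac12g_S$. The shrinking cylinder is $\bar g(t)=g_{\R^k}+|t|g_S$. We write $\mathbf x$ for its Euclidean coordinate, and
\[
y=\mathbf x/\sqrt{|t|},\qquad \tau=-\log|t|,\qquad r=R^{-1/2},\qquad E=2n+2 .
\]
The time $t_0=-e^{-\tau_0}$ is always very negative. A \emph{worldline} is a curve $t\mapsto(x,t)$. A $\delta$-\emph{neck} is a ball which, after rescaling, is $\delta$-close in $C^{[1/\delta]}$ to a ball of radius $1/\delta$ in $\bar g(-1)$.

All cylindrical $\kappa$-solutions have the same asymptotic reduced volume, so they are noncollapsed with a common $\kappa$. A \emph{limit flow} is a nonflat pointed smooth limit of cylindrical $\kappa$-solutions. By Perelman's compactness theorem (\cite[\S11]{Per}, \cite[Chapter 20]{Chow}), any sequence of limit flows with $R=1$ at the base points subconverges to a limit flow. Limit flows are complete, have $\Rm\ge0$ and satisfy the Harnack inequality, but are not known a priori to have bounded curvature. Their asymptotic solitons are locally symmetric \cite{MW} and have reduced volume at least that of the cylinder.

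For a time-dependent tensor $h$ let
\[
|h|_a=\sum_{i+j\le a}r^{i+2j}|\nabla^i\partial_t^jh| .
\]
Compactness gives $|\Rm|_a\le C_aR$. Hence the metric $Rg+R^2dt^2$ on $\cM=M\times(-\infty,t_0]$ is complete, with uniformly bounded geometry. Balls $B(P,A)$ and distances in spacetime refer to this metric.

\begin{lem}\label{rho}
Let $g$ be a cylindrical limit flow and $\rho(x,t)=d_t(x,q)+\sqrt{|t|}$. On $\cM$ the following hold.
\begin{enumerate}
\item $r\le C\rho$, and $r/\rho\to0$ uniformly as $\rho^2/|t|\to\infty$.
\item $|\rho(P')-\rho(P)|\le C(A)\,r(P)$ for $P'\in B(P,A)$.
\item $R\le C\rho^2/t^2$.
\item $M$ is simply connected.
\item For any $\delta>0$, every $P$ is joined to the center of a $\delta$-neck by a path on which $R\le C(n)R(P)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $R\rho^2\le A$ at $P$, compactness gives $|t|^{-1}\le CR(q,t)\le C(A)R(P)$. This proves (1). By \cite[Lemma 8.3]{Per} we have $|\partial_t\rho|\le C(\sqrt R+|t|^{-1/2})$, and (2) follows by integration. The same lemma shows that a given deck transformation moves a lift of $q$ by $O(\sqrt{|t|})$. The resulting loop lies in a neck for $t\ll0$, which proves (4).

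Let $\ell$ be a reduced distance and $s$ the backward time. Then $R+|\nabla\ell|^2+|\partial_s\ell|\le C\ell/s$ and $d^2(x,x')\le Cs(1+\ell(x)+\ell(x'))$; see \cite{Per,Ye}. Since $\ell$ is bounded along the worldline of $q$, we get (3). For (5), base $\ell$ at $P$ and join successively its minimum points at the backward times $2^jr(P)^2$, $j\geq0$, by worldlines and geodesics. On this path $\ell\le C$, and it eventually stays within $C\sqrt s$ of $q$.
\end{proof}

By a \emph{model} we mean the cylinder, or the product of $\R^{k-1}$ with an $(m+1)$-dimensional Bryant soliton of any scale. The models are closed under pointed limits of rescalings. By the standard asymptotics of the Bryant soliton, away from the tips they form a family
\begin{equation}\label{model}
g_b=g_{\R^k}+(|t|+b\cdot\mathbf x)g_S+|b|^2\varphi_1(s)g_S-\varphi_2(s)\frac{(b\cdot d\mathbf x)^2}{|b|^2},\qquad s=\frac{|t|+b\cdot\mathbf x}{|b|^2},
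\end{equation}
with $b\in\R^k$ and $g_0=\bar g$. Here $\varphi_1=O(\log s)$ and $\varphi_2=O(1/s)$, each derivative gains a factor $1/s$, and the speed of $g_b$ is $1/|b|$ for $b\ne0$.

\begin{defn}[tame solutions]
A cylindrical $\kappa$-solution is \emph{tame} if its curvature-normalized limits at points $P_i$ with $R(P_i)\to0$ are all models.
\end{defn}

Models are tame. Proposition \ref{tame} will show that every cylindrical $\kappa$-solution is.

\subsection{The asymptotic invariant}

\begin{theorem}[{Bamler--Lai \cite[Theorems 1.1, 1.4--1.7, 1.9 and the definition of $\Q$]{BL}}]\label{BLthm}
Let $g$ be a cylindrical $\kappa$-solution. There are coordinates, evolving by rescaled harmonic map heat flow, in which $|t|^{-1}g(t)=\bar g(-1)+\mathsf u_\tau$, and the following hold.
\begin{enumerate}
\item[(a)] If $\Q=0$, then $\mathsf u_\tau=O(e^{\tau/2})$ in $C^\infty_{loc}$, and $g$ is a model. If $\Q\neq0$, then in $C^\infty_{loc}$
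\[
\mathsf u_\tau=\big(\langle c(\tau)y,y\rangle-2\tr c(\tau)\big)g_S+\sum a_{ij}(\tau)\,dy_idy_j+o(|\tau|^{-1}),
\]
where $a_{ij}=O(|\tau|^{-1})$ and $\|c(\tau)\|$ is comparable to $|\tau|^{-1}$. The entries of $\Q$ are read off from the asymptotics of $c(\tau)$, the nonzero ones corresponding to eigenvalues of size comparable to $|\tau|^{-1}$.
\item[(b)] $\Q$ is invariant under time translation and scales like a length. It is continuous under pointed smooth convergence to a cylindrical limit, within the class of noncollapsed $\mathbb F$-limits. In particular, if $\Q(g_i)\to0$, then a cylindrical limit flow of the $g_i$ has $\Q=0$, that is, it has coordinates as above with $\mathsf u_\tau=O(e^{\tau/2})$.
\item[(c)] If $\Q(g)=\Q(g')$, then for all $J$ and $a$ the coordinates can be chosen so that $\mathsf u_\tau-\mathsf u'_\tau=O(|\tau|^{-J})$ in $C^a$ on the almost cylindrical region $|y|\le J\sqrt{\log|\tau|}$.
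\item[(d)] For every $\Q$ with $\Q_1>0$ there is a $\mathbb Z_2^k\times SO(m+1)$-invariant oval $\cO_\Q$ on $S^n$ with invariant $\Q$. The invariant of $\R^l\times\cO_\Q$ is $(0,\dots,0,\Q)$.
\item[(e)] For every $\varepsilon$ there is a $\delta$ such that, if $(x,t)$ is the center of a $\delta$-neck at scale $\varrho$, then $(x,s)$ is the center of an $\varepsilon$-neck at scale $\sqrt{\varrho^2+t-s}$ for all $s\le t$.
\end{enumerate}
\end{theorem}

Part (e) is \cite[Theorem 1.9]{BL} with the initial time sent to $-\infty$. It passes to limit flows. A locally symmetric shrinker containing an $\varepsilon$-neck is the cylinder, so there is $\delta_0>0$ such that
\begin{equation}\label{neck}
\text{every limit flow which contains a $\delta_0$-neck is cylindrical.}
\end{equation}
Since $\Q$ depends only on the asymptotics, (c) and (d) give $\Q(\R^l\times g)=(0,\dots,0,\Q(g))$ for every $g$.

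\subsection{A diameter estimate}
We use the following consequence of the second variation formula. Let $\Sigma^m$ be a submanifold of a complete manifold with $\sec\geq0$, with mean curvature vector $\vec H$. If a unit speed geodesic $\gamma$ of length $D$ starts on $\Sigma$ and realizes the distance from $\Sigma$ to $\gamma(D)$, then
\begin{equation}\label{focal}
D\,\langle\vec H,\gamma'(0)\rangle\le m .
\end{equation}

\begin{lem}\label{diam}
If $\Q_1>0$, then $\operatorname{diam}g(t)\le C|\tau|\sqrt{|t|}$ and $R\le C\tau^2/|t|$. In particular $M$ is compact and $\vv=0$.
\end{lem}

\begin{proof}
We work in the metric $|t|^{-1}g(t)$. Since $\Rm\ge0$, the matrix $|\tau|c(\tau)$ is uniformly negative definite. Let $x$ be a point whose distance $D$ from the fiber $\{y=0\}$ tends to infinity as $\tau\to-\infty$. Shortest geodesics from this fiber to $x$ subconverge to a ray in the direction of a unit vector $\omega\in\R^k$.

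The functions $d(x,\cdot)-D$ subconverge to a concave $1$-Lipschitz function on the cylinder. It is constant on the fibers and decreases at unit rate along the ray. Hence a shortest geodesic from the fiber $\{y=\omega\}$ to $x$ also starts almost in the direction $\omega$. This fiber has $\vec H=-m\,c(\tau)\omega+o(|\tau|^{-1})$, so \eqref{focal} gives $D\le C|\tau|$. The curvature bound follows from Lemma \ref{rho}(3).
\end{proof}

\section{Linearized equations and barrier}\label{s:lin}

In this section we study the linearization of $\partial_t\tilde g=-2\Ric(\tilde g)+\Lie_V\tilde g$ at a Ricci flow $g$, namely
\begin{equation}\label{lin}
\Box_Lh=\Lie_{V-Z(h)}g,\qquad \Box_L=\partial_t-\Delta_L,\qquad Z(h)=\operatorname{div}h-\tfrac12\nabla\tr h,
\end{equation}
where $\Delta_L$ is the Lichnerowicz Laplacian. For vector fields put $\Box X=\partial_tX-\Delta X-\Ric(X)$. Recall that
\[
\Box_L\Ric=0,\quad \Box_L\Lie_Xg=\Lie_{\Box X}g,\quad Z(\Lie_Xg)=\partial_tX-\Box X,\quad(\partial_t-\Delta)|X|\le|\Box X| .
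\]
The solutions $(h,V)=(\Lie_Xg,\partial_tX)$ are called \emph{pure gauge}. As $\sec\ge0$, the weak and strong tensor maximum principles apply to $\Box_L$; see \cite[Chapter 12]{Chow}.

\subsection{A vanishing theorem}
Let $g$ be tame. Let $\cF$ consist of the models and of all curvature-normalized pointed limits of $g|_{t\le t_0}$, up to the time of the base point. This family is compact, and its members have bounded curvature. Their asymptotic solitons are models, so they are cylindrical by \eqref{neck}. Each nonflat de Rham factor contributes a nonflat factor to the asymptotic soliton. Hence every member is $\R^j\times\cN_0$, where $\cN_0$ is irreducible and has $\Ric>0$.

\begin{prop}[vanishing theorem and barrier]\label{van}
Let $p>1$. On every member of $\cF$ the following hold.
\begin{enumerate}
\item[(a)] If $\Box_Lh=0$ and $|h|\le CR^p$, then $h=0$.
\item[(b)] There is a tensor $B_p\ge R^pg$ with $\Box_LB_p\ge R^{p+1}g$ and $|B_p|_a\le C(a,p,\cF)R^p$.
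\end{enumerate}
\end{prop}

\begin{proof}
Let $\cF_j$ be the closed subfamily of flows which split off $\R^j$. Then $\cF_{k+1}=\emptyset$, and we argue by downward induction on $j$.

\emph{Step 1: (a) on $\cF_j$ implies (b) on $\cF_j$.} Let $B^s$ be the bounded solution of $\Box_LB^s=R^{p+1}g$ for $t>s$ which vanishes for $t\le s$. Then $B^s\ge0$. Since $|\Box_L(R^pg)|\le CR^{p+1}$, the maximum principle shows that $\sup|B^s|/R^p$ is finite. This supremum is bounded uniformly in $s$ and in the flow. Otherwise we divide by it and rescale at points where it is almost attained, and the limit contradicts (a). Let $B$ be a limit of $B^s$ as $s\to-\infty$. Then $B_p=CB+R^pg$ has the required properties, by interior estimates.

\emph{Step 2.} Assume (b) on $\cF_{j+1}$, and let $\lambda_{j+1}$ be the $(j+1)$-st smallest eigenvalue of $\Ric$. We claim that there is $\delta>0$ such that, on every member of $\cF$,
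\begin{equation}\label{onesided}
\Box_Lh=0,\ \ h\le R^pg\quad\Longrightarrow\quad h\le\tfrac12R^pg\ \text{ wherever }\lambda_{j+1}\le\delta R .
\end{equation}
If not, the flows rescaled at offending points $P_i$ subconverge to some $(\cN,P)\in\cF_{j+1}$. On the past of $P$ choose a proper smooth function $\zeta\geq\frac12$ with $\zeta(P)=1$ and with $\log\zeta$ varying so slowly that $\Box_L(\zeta B_p)>0$. Transplant $\zeta B_p$ from the compact set $\{\zeta\le K\}$ to the $i$-th flow. The maximum principle gives $h_i\le 2K^{-1}\zeta B_p$ there. For large $K$ this is a contradiction at $P_i$.

\emph{Step 3: (a) on $\cF_j\setminus\cF_{j+1}$.} Write the flow as $\R^j\times\cN_0$. For a parallel field $\xi$, the function $|h(\xi,\cdot)|$ is a subsolution of the heat equation and is at most $CR$. The conjugate heat kernel measures based at time $t$ satisfy $\int R\,d\nu_s\le n/(2(t-s))$; see \cite{Bam}. Hence $h(\xi,\cdot)=0$.

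Let $\theta\ge0$ be the least number with $h\le\theta\Ric$ on $\mathcal K=\{\lambda_{j+1}\ge\delta R\}$. It is finite because $R$ is bounded. Let $\mu\ge0$ be the least number with $h-\theta\Ric\le\mu R^pg$ everywhere. By \eqref{onesided} we have $\mu\le\mu/2$. Thus $h\le\theta\Ric$ everywhere.

Suppose that $\theta>0$, and take points of $\mathcal K$ where $\theta$ is almost attained. There $\frac12\theta\delta R\le CR^p$, so $R$ is bounded below. We pass to a limit at these points. It is again of the form $\R^j\times\cN_0$ with $\cN_0$ irreducible, and now $\theta\Ric-h\ge0$ has a null vector tangent to $\cN_0$. By the strong maximum principle the null space is parallel at earlier times, so $h=\theta\Ric$ there. This contradicts $|h|\le CR^p$, since $\inf R=0$. Therefore $h\le0$, and likewise $-h\le0$.
\end{proof}

\begin{cor}\label{semi}
On the members of $\cF$ the following hold.
\begin{enumerate}
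\item[(a)] For every $\delta>0$ there is $A$ such that all solutions of $\Box_Lh=0$ on $B(P,A)$ satisfy $(|h|R^{-E})(P)\le\delta\sup_{B(P,A)}|h|R^{-E}$.
\item[(b)] A solution of \eqref{lin} with $|h|_{10}+r|V|_{10}\le R^E$ is pure gauge, with $|X|\le CrR^E$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (a) follows from Proposition \ref{van}(a) by compactness. For (b), note that $(\partial_t-\Delta)\tr B_{E-1/2}\ge R^{E+1/2}$. With this barrier we solve $\Box X=V-Z(h)$ from $t=-\infty$, with $|X|\le CR^{E-1/2}$. Then $h-\Lie_Xg$ vanishes by Proposition \ref{van}(a), and $V=\Box X+Z(h)=\partial_tX$.
\end{proof}

\subsection{The linearized flow on the cylinder}
For a symmetric tensor $h$ on the cylinder, let $u[h](y,\tau)$ be the average over the fiber of $\frac1m\tr_{|t|g_S}h$. By the divergence theorem $u[\Lie_X\bar g]=0$. Hence, if $(h,V)$ solves \eqref{lin}, then $u=u[h]$ satisfies
\begin{equation}\label{OU}
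\partial_\tau u=\Delta u-\tfrac12y\cdot\nabla u+u .
\end{equation}

\begin{lem}\label{cyl}
Let $(h,V)$ solve \eqref{lin} on the cylinder for $\tau\le\tau_1$, with $|h|_{9}+r|V|_{9}\le C(1+|y|)^C$. Then $u$ is a polynomial in $y$ of degree at most two, and $(h,V)$ differs from $(\hat h,Z(\hat h))$ by a pure gauge solution, where $\hat h=u|t|g_S$. If $\Box_Lh=0$ and $|h|\le Ce^{\tau/2}(1+|y|)^C$, then $h=\hat h$ and $u$ is affine in $y$.
\end{lem}

\begin{proof}
In the variables $(y,\tau)$, the spatial parts of $\Box$ and $\Box_L$ are self-adjoint in the Gaussian $L^2$ space, with discrete spectrum. So for small $\varepsilon>0$ we can solve $\Box X=V-Z(h)$, mode by mode, with $\|r^{-1}X\|\le Ce^{-\varepsilon\tau}$. Then $h-\Lie_X\bar g$ is a sum of modes of $\Delta-\frac12y\cdot\nabla+2\Rm$ with nonnegative eigenvalue.

This operator is negative on mixed tensors and on trace-free spherical tensors. On Euclidean tensors its only nonnegative modes are the constants. On multiples of $g_S$ they are the Hermite polynomials of degree $j\le2$, with eigenvalue $1-\frac j2$, and the first spherical harmonics, with eigenvalue $\frac{m-2}{2(m-1)}<\frac12$. The constant Euclidean modes and the first spherical harmonics have the form $\Lie_Y\bar g$ with $\Box Y=0$, where $Y$ is a linear field on $\R^k$ or a conformal field on $S^m$. Both assertions follow.
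\end{proof}

\section{Comparisons and their extension from the parabolic region}\label{s:ext}

In this section we show that the difference of two flows is controlled by its size on a fixed part of the parabolic region.

\subsection{Comparisons}
Let $(M,g)$ and $(M',g')$ be limit flows. A \emph{comparison} $\Psi=(\psi_t)$ is a smooth map from an open subset of $\cM$ to $M'$ which is a local diffeomorphism at each time. We put
\[
h=\psi_t^*g'(t)-g(t),\qquad V=(d\psi_t)^{-1}\partial_t\psi_t,\qquad |\Psi|_a=|h|_a+r|V|_a .
\]
Then $\tilde g=g+h$ solves $\partial_t\tilde g=-2\Ric(\tilde g)+\Lie_V\tilde g$. For arbitrary maps let $\dd(\Phi,\Psi)=r^{-1}d_{g'(t)}(\phi_t,\psi_t)$. Since $g'(t)$ is nonincreasing, two comparisons satisfy, along each worldline and for $s<t$,
\begin{equation}\label{world}
d_{g'(t)}(\psi_t,\tilde\psi_t)\le d_{g'(s)}(\psi_s,\tilde\psi_s)+\int_s^t\big(|\partial_t\psi|+|\partial_t\tilde\psi|\big) .
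\end{equation}

\begin{defn}[defect]
Let $\Phi:\cM\to M'$ be any map, not necessarily continuous. Its \emph{defect} $\ee(\Phi)(P)$ is the infimum of the numbers $\varepsilon\le1$ for which there is a comparison $\Psi$ with $|\Psi|_4\le\varepsilon$ and $\dd(\Phi,\Psi)\le\varepsilon$ on $B(P,1)$. If there is no such number, the defect is $1$.
\end{defn}

Thus a bound $\ee(\Phi)\le W$ says nothing where $W\ge1$. Where $W$ is small, Lemma \ref{smooth} replaces $\Phi$ by a comparison of size $CW$, with as many derivatives as we wish.

\begin{defn}[flying wings and admissible pairs]
A \emph{flying wing} is a cylindrical $\kappa$-solution with $k\ge2$ and $0=\Q_1<\Q_2$, which is a steady gradient soliton with $\Ric>0$. A pair $(g,g')$ of a tame solution and a limit flow is \emph{admissible} if (A) $g$ is a model, or (B) $\vv(g)=0$, or (C) both are flying wings.
\end{defn}

Case (C) relies on Lemma \ref{wing} and Section \ref{s:slide}, and is not used before Section \ref{s:wuniq}. The constants below are unaffected by time translations of $g'$, and in case (A) they are the same for all models.

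\subsection{Local improvement}

\begin{lem}[asymptotic rigidity]\label{rigid}
Let $\cN,\cN'$ be limit flows, and suppose that $\cN$ is a model or that both are flying wings. Let $\Phi$ be a comparison on $\{R<\eta,\ t\le t_1\}$ with $|\Phi|_{19}\le CR^E$. Then there is an isometry of flows $I:\cN\to\cN'$ such that $\phi_s(x)\to I(x)$ as $s\to-\infty$, whenever $R(x,s)\to0$.
\end{lem}

\begin{proof}[Proof when $\cN$ is a model]
We first show that $\cN'$ has bounded curvature at each very negative time. If $\cN$ is the cylinder, $\phi_t$ is a covering. Otherwise let $\Omega=\{R(\cdot,t)\le\eta'\}$. The spheres $S^m$ in $\partial\Omega$ have mean curvature comparable to $R$, pointing out of $\Omega$. For small $\eta'$ this remains true in the metric $\phi_t^*g'$.

Let $x'$ lie at distance $D\ge1$ from $\phi_t(\Omega)$. Choose a point of $\partial\Omega$ whose image almost realizes this distance, and is closest to $x'$ within the image of its sphere. The shortest geodesic from there to $x'$ starts almost along the outer normal. By \eqref{focal}, $D$ is bounded, and so is $R(x')$ by compactness.

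An asymptotic soliton of $\cN'$ is covered by the cylinder. It has at least the reduced volume of the cylinder, so it is the cylinder. In the parabolic region of $\cN'$ we have $r^3|\nabla R|=O(e^{\tau/2})$. By Theorem \ref{BLthm}(a), $\cN'$ is a model for very negative times. It remains one later, by the bound $|\partial_tR|\le CR^2$ and forward uniqueness \cite{CZ}.

The map $\Phi$ preserves $R^{-1}$ up to $O(R^{E-1})$ and $\nabla R^{-1}$ up to $O(R^{E-1/2})$. In $g_b$ we have $|\nabla R^{-1}|\to2|b|/m$ as $R\to0$. So $\cN$ and $\cN'$ are cylinders with the same extinction time, or Bryant products with the same speed.

Fix $x$ with $R(x,s)\to0$. The differential of $\phi_s$ at $x$ preserves the metric and the spherical eigenspace of $\Ric$ up to $O(R^E)$. In the Bryant case it also preserves the direction of $\nabla R$ up to $O(R^{E-1/2})$. The isometries of a model act transitively on the frames adapted to these data over each level set of $R$. Hence there are isometries $I_s$ whose $1$-jet at $x$ agrees with that of $\phi_s$ up to $O(R^{E-1})$, in scale invariant terms. By Lemma \ref{jet}, $\dd(I_s,\Phi)=O(R^{E-1})$ on $B((x,s),A)$ for every fixed $A$. Any other worldline $\tilde x$ with $R\to0$ stays at bounded distance from $(x,s)$, so $d_{g'(s)}(I_s(\tilde x),\phi_s(\tilde x))\to0$. By \eqref{world}, $\phi_s(\tilde x)$ converges. Its limit is $I(\tilde x)$, where $I=\lim I_s$.
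\end{proof}

\begin{lem}[local improvement]\label{improve}
For an admissible pair there are constants $C_1,\eta_1>0$ with the following property. Let $t(P_i)\to-\infty$ and $A_i\to\infty$. Let $W_i=\lambda_iR^E$, where $\varepsilon_i=W_i(P_i)$ is bounded, and suppose that $\ee(\Phi_i)\le W_i$ on $B(P_i,A_i)$.
\begin{enumerate}
\item[(a)] There are comparisons $\Psi_i$, defined on balls about $P_i$ of radius tending to infinity, such that $|\Psi_i|_4=o(\varepsilon_i)$, and $\dd(\Psi_i,\Phi_i)\le C_1W_i$ wherever $W_i\le\eta_1$.
\item[(b)] If $\Psi_i$ and $\tilde\Psi_i$ have these properties, for any fixed constants in place of $C_1,\eta_1$, then $\dd(\Psi_i,\tilde\Psi_i)=o(\varepsilon_i)$ on $B(P_i,2)$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to argue along a subsequence. Rescale so that $R(P_i)=1$, and let $\cN$ be the limit of $g$ at $P_i$. It is a model, or in case (C) possibly $g$ itself. By Lemma \ref{smooth} we may assume that $\Phi_i$ is a comparison on $\{W_i<\eta\}$, with $|\Phi_i|_{20}\le CW_i$.

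Suppose that $\varepsilon_i\to0$. Then $\varepsilon_i^{-1}(h_i,V_i)$ converges to a solution of \eqref{lin} on all of $\cN$. By Corollary \ref{semi}(b) it equals $(\Lie_Xg,\partial_tX)$ with $|X|\le CrR^E$. We take $\Psi_i=\Phi_i\circ\exp(-\varepsilon_iX)$.

Suppose that $\varepsilon_i\to\lambda>0$. The set $\{\lambda R^E<\eta\}$ in $\cN$ is nonempty and connected. On it $\Phi_i$ converges to a comparison $\Phi$ into a limit $\cN'$ of $g'$. If $\cN=g$ is a flying wing, then $\cN'=g'$, because the image points have curvature bounded below. Let $I$ be given by Lemma \ref{rigid}. At centers of sufficiently fine necks, Theorem \ref{BLthm}(e) and \eqref{world} give $\dd(I,\Phi)\le C\lambda R^E$. Every point of $\cN$ is at uniformly bounded distance from a unit ball of such centers. By Lemma \ref{jet}, the same bound therefore holds on $\{\lambda R^E\le2\eta_1\}$ if $\eta_1$ is small. We obtain $\Psi_i$ by transplanting $I$ to the approximating flows. This proves (a).

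For (b), the functions $\varepsilon_i^{-1}\dd(\Psi_i,\tilde\Psi_i)$ are locally bounded and uniformly Lipschitz in both cases; when $\varepsilon_i\to0$ this follows from Lemma \ref{jet}. By \eqref{world}, their limit at $(x,t)$ is at most $CR(x,s)^{E-1/2}$, for every $s<t$ with $R(x,s)$ small. The worldlines on which $R\to0$ are dense in $\cN$, so the limit vanishes.
\end{proof}

\subsection{Extension of comparisons}
Let
\[
\cP=\{|y|\le10\sqrt{\log|\tau|},\ \tau\le\tau_0\},\qquad \cP_L=\{|y|\le L,\ \tau\le\tau_0\}.
\]
A \emph{chart} for $g$ is a comparison $\chi$ from the region $\cP$ of the cylinder to $g$ such that
\begin{equation}\label{chart}
|\chi|_{20}\le C|\tau|^{-1}(1+|y|)^{2E}.
\end{equation}
For $|b|\le\sqrt{|t_0|}/|\tau_0|$, formula \eqref{model} gives charts for the models, with uniform $C$. We use a chart to regard $\cP_L$ as a subset of $\cM$, and to pull tensors back to $\cP$. Worldlines satisfy $dy/d\tau=y/2+o(1)$, so they do not leave $\cP_L$ backward in time. We take the worldline of $q$ in $\cP_1$.

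\begin{prop}[extension]\label{extend}
Let $(g,g')$ be admissible, and let $g$ have a chart. There are $L$ and $C$ such that the following holds for all sufficiently negative $\tau_0$. Let $w(\tau)>0$ satisfy $0\le w'\le w/4$ and $w\le|\tau|^{-1/2}$. If $\Phi_0$ is a comparison on $\cP_L$ with $|\Phi_0|_4\le w$, then there is a comparison $\Phi$ with
\[
|\Phi|_{20}\le Cw(\tau)(1+|y|)^{2E}\ \text{ on }\cP,\qquad \dd(\Phi,\Phi_0)\le Cw\ \text{ on }\cP_L .
\]
\end{prop}

\begin{proof}
For $\varepsilon>0$ define on $\cM$
\[
W=(R\rho^2)^E\big(w(-2\log\rho)+\varepsilon\big).
\]
Call $\Lambda$ \emph{attained} if some map $\Phi:\cM\to M'$ equals $\Phi_0$ on $\cP_L$ and has $\ee(\Phi)\le\Lambda W$. Since $\inf W>0$, all large numbers are attained. We claim that $\Lambda/2$ is attained whenever $\Lambda\ge\Lambda_0$ is, where $\Lambda_0$ does not depend on $\varepsilon$, $w$ or $\tau_0$. Below, $o(\cdot)$ refers to $L\to\infty$, with $|\tau_0|$ and $\Lambda_0$ large in terms of $L$. In particular $w=o(\Lambda W)$ on $\cP_L$.

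By Lemma \ref{rho}, $W$ varies by a factor at most $K$ on unit balls. Let $\mathcal S$ be the set of points with $\Lambda W\le2K$ that lie within distance $1$ of $\cM\setminus\cP_L$. For $P\in\mathcal S$, the same lemma shows that $W/R^E$ is almost constant on a ball about $P$ whose radius tends to infinity with $L$. So Lemma \ref{improve}(a) gives comparisons $\Psi_P$ with $|\Psi_P|_4=o(\Lambda W(P))$, uniformly in $P\in\mathcal S$. Define
\[
\Phi'=\Phi_0\ \text{ on }\cP_L,\qquad \Phi'(P)=\Psi_P(P)\ \text{ for }P\in\mathcal S\setminus\cP_L,
\]
and $\Phi'=\Phi$ elsewhere. We check that $\ee(\Phi')(P)\le\frac12\Lambda W(P)$. This is clear if $\Lambda W(P)\ge2$ or $B(P,1)\subset\cP_L$. Otherwise $P\in\mathcal S$, and it suffices to show that
\begin{equation}\label{match}
\dd(\Psi_P,\Phi')(P')=o(\Lambda W(P))\qquad\text{for }P'\in B(P,1).
\end{equation}

If $P'\notin\cP_L$, then $P'\in\mathcal S$, and \eqref{match} is Lemma \ref{improve}(b) for $\Psi_P$ and $\Psi_{P'}$. If $P'=(x,t)\in\cP_L$, we follow its worldline back to the time $\Theta t$, for a large fixed $\Theta$. It stays in $\cP_L$, where $\Phi=\Phi_0$, and $W$ drops by a factor comparable to $\Theta^{-E}$. By Lemma \ref{improve}(a) and \eqref{world},
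\[
\dd(\Psi_P,\Phi_0)(P')\le\big(C\Theta^{1/2-E}+o(1)\big)\Lambda W(P).
\]
Since $\Theta$ is arbitrary, \eqref{match} and the claim follow.

Thus $\Lambda_0$ is attained for every $\varepsilon$. On $\cP$ we have $W\le C(1+|y|)^{2E}(w(\tau)+\varepsilon)$. We apply Lemma \ref{smooth}, let $\varepsilon\to0$, and use the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{cor}\label{charts}
Every cylindrical $\kappa$-solution has a chart $\chi$. If $\Q_1>0$, it can be chosen so that every limit of $|\tau|\,u[\chi^*g-\bar g](\cdot,\tau)$ as $\tau\to-\infty$ is a quadratic polynomial with uniformly negative definite Hessian.
\end{cor}

\begin{proof}
The coordinates of Theorem \ref{BLthm} form a comparison from the cylinder to $g$, in which $V$ is the DeTurck field of $\mathsf u_\tau$. Apply Proposition \ref{extend} to the pair $(\bar g,g)$, with $w=C/|\tau|$. The limits in question solve \eqref{OU}, so they are analytic in $y$. On $|y|<L$ they are given by Theorem \ref{BLthm}(a), because $u$ vanishes on Lie derivatives.
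\end{proof}

Similarly, composing the two coordinate systems of Theorem \ref{BLthm}(c) gives a comparison in which $V$ is the difference of two DeTurck fields. Thus, if $\Q(g)=\Q(g')$, then for all $J$ and $a$ there is a comparison from $g$ to $g'$ with
\begin{equation}\label{close}
|\Phi|_{a}\le|\tau|^{-J}\qquad\text{on }\big\{\rho\le J\sqrt{|t|\log|\tau|}\big\},\quad \tau\ll0 .
\end{equation}

\section{Spectral analysis and uniqueness of ancient ovals}\label{s:spec}

In this section we show that closeness of a sufficiently high polynomial order forces two flows to be isometric.

\subsection{Spectral ODE}
Let $(h,V)$ be defined on $\cP$, with $|h|_2+r|V|_2\le Cw(\tau)(1+|y|)^C$. Suppose that it solves \eqref{lin} on the cylinder up to an error $Cw(1+|y|)^C/(|t||\tau|)$. Cut off $u[h]$ between $|y|=5\sqrt{\log|\tau|}$ and $|y|=9\sqrt{\log|\tau|}$, and let $u_j(\tau)$ be its Hermite component of degree $j$. The Gaussian weight is at most $|\tau|^{-6}$ in the cutoff region. So the computation leading to \eqref{OU} gives
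\begin{equation}\label{ode}
\Big|\frac{du_j}{d\tau}-\Big(1-\frac j2\Big)u_j\Big|\le\frac{Cw}{|\tau|},\qquad j=0,1,2 .
\end{equation}

\subsection{Improvement in the parabolic region}

\begin{prop}\label{unique}
\begin{enumerate}
\item[(I)] A cylindrical limit flow $g'$ with $\Q=0$ is a model.
\item[(II)] Let $g$ be tame with $\Q_1>0$. Then every cylindrical $\kappa$-solution $g'$ with $\Q(g')=\Q(g)$ is isometric to a time translate of $g$.
\end{enumerate}
\end{prop}

For flows of bounded curvature, (I) is contained in Theorem \ref{BLthm}(a). We need it without that hypothesis.

\begin{proof}
In case (I) let $g=g_b$, starting with $b=0$. The pair $(g,g')$ is admissible, in case (II) by Lemma \ref{diam}. Let $L$ be as in Proposition \ref{extend}. We shall choose $N$ large and then $\tau_0\le-4N$ very negative, and $o(\cdot)$ refers to this limit. The constants $C$ do not depend on $N$, on $\tau_0$, or on the number $\Lambda$ below.

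\emph{Claim. Let $w=\Lambda|\tau|^{-N}$ with $0<\Lambda\le1$, and let $\Phi_0$ be a comparison on $\cP_L$ with $|\Phi_0|_4\le w$. After translating $g'$ in time by at most $Cw(\tau_0)|t_0|$, and in case (I) changing $b$ by at most $Cw(\tau_0)\sqrt{|t_0|}$, there is a comparison $\Phi_1$ on $\cP_L$ with $|\Phi_1|_4\le w/2$ and $\dd(\Phi_1,\Phi_0)\le C|\tau|w$.}

\emph{Step 1: extension.} Let $\Phi$ be given by Proposition \ref{extend}, and put $\chi'=\Phi\circ\chi$. Let $h=\chi'^*g'-\chi^*g$ on $\cP$, and let $V$ be the difference of the vector fields of $\chi'$ and $\chi$. Then
\begin{equation}\label{size}
|h|_{10}+r|V|_{10}\le Cw(1+|y|)^{C}.
\end{equation}
Subtract the evolution equations of $\chi'^*g'$ and $\chi^*g$. By \eqref{chart} and \eqref{size}, the result is \eqref{lin} up to an error of the size allowed in \eqref{ode}.

\emph{Step 2: normalization at $\tau_0$.} We arrange that $|u_0(\tau_0)|+|u_1(\tau_0)|=o(w(\tau_0))$. In case (I) we keep $\chi'$ and replace $b$ by $b+\sqrt{|t_0|}\,z$. By \eqref{model}, this changes $u_1(\tau_0)$ by $-z\cdot y+o(|z|)$.

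In case (II) we precompose $\chi'$ with the translation $\mathbf x\mapsto\mathbf x+|\tau_0|\sqrt{|t_0|}\,z$. By Corollary \ref{charts}, this changes $u_1(\tau_0)$ by $\langle\mathcal Az,y\rangle+o(|z|)$, where the matrix $\mathcal A$ is uniformly invertible.

In both cases some $z$ with $|z|\le Cw(\tau_0)$ removes $u_1(\tau_0)$. Finally we replace $g'(t)$ by $g'(t+\sigma|t_0|)$ and keep the maps. This changes $u(\cdot,\tau_0)$ by $-\sigma+o(|\sigma|)$, so some $|\sigma|\le Cw(\tau_0)$ removes $u_0(\tau_0)$. Each of these operations changes $(h,V)$ by at most $Cw(\tau_0)e^{(\tau-\tau_0)/2}(1+|y|)^C$. Since $w'\le w/4$, both \eqref{size} and \eqref{ode} persist. We continue to write $\chi'=\Phi\circ\chi$.

\emph{Step 3: the modes are small.} We integrate \eqref{ode} from $-\infty$ for $j=2$, and backward from $\tau_0$ for $j=0,1$. This gives
\begin{gather*}
|u_2(\tau)|\le\frac CNw(\tau),\\
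|u_j(\tau)|\le e^{\frac{\tau-\tau_0}2}|u_j(\tau_0)|+C\int_\tau^{\tau_0}e^{\frac{\tau-s}2}\frac{w(s)}{|s|}\,ds\qquad(j=0,1).
\end{gather*}
Hence all three components are $o(w(\tau))$, uniformly in $\tau\le\tau_0$.

\emph{Step 4: local gauges.} For integers $i\ge0$ let $\tau_i=\tau_0-i$, $w_i=w(\tau_i)$ and $D_i=\cP_{2L}\cap\{|\tau-\tau_i|\le2\}$. Consider any limit of $w_i^{-1}(h,V)$, rescaled to time $\tau_i$, as $N,|\tau_0|\to\infty$ with $i$ arbitrary. It satisfies the hypotheses of Lemma \ref{cyl}, and $u=0$ by Step 3. So it is pure gauge. After subtracting a Killing field, we may assume that its generator is bounded on $D_i$ in terms of the constant in \eqref{size}. Consequently there are comparisons $\Psi_i$ on $D_i$ with
\[
|\Psi_i|_6=o(w_i),\qquad\dd(\Psi_i,\Phi)\le Cw_i,
\]
uniformly in $i$.

\emph{Step 5: gluing.} On $D_i\cap D_{i+1}$ write $\Psi_{i+1}=\Psi_i\circ\exp X_i$. By Lemma \ref{jet}, $X_i$ has scale invariant size $O(w_i)$, while $\Lie_{X_i}\bar g$ and $\partial_tX_i$ have size $o(w_i)$. So, up to $o(w_i)$, $X_i$ is a time-independent Killing field of the cylinder. We write this field as $K_i+T_i$, where $K_i\in\mathfrak{so}(k)\oplus\mathfrak{so}(m+1)$ and $T_i$ is a translation. Put
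\[
Y_i=\sum_{j\ge i}K_j-\sum_{j<i}T_j,\qquad\text{so that}\qquad Y_i=K_i+T_i+Y_{i+1}.
\]
The scale invariant size of $Y_i$ on $D_i$ is at most
\[
C\sum_{j\ge i}w_j+C\sum_{j<i}e^{-(i-j)/2}w_j\le\frac CN|\tau_i|w_i .
\]
Precompose $\Psi_i$ with the isometry of the cylinder generated by $Y_i$. By \eqref{chart}, this increases $|\Psi_i|_5$ by at most $Cw_i/N$. Consecutive maps now agree up to $o(w_i)+C|\tau_i|w_i^2=o(w_i)$, together with their derivatives. Interpolating between them in $\tau$ gives $\Phi_1$ with $|\Phi_1|_4=o(w)$. This proves the claim.

By Theorem \ref{BLthm}(b) in case (I), and by \eqref{close} in case (II), the hypothesis of the claim holds with $\Lambda=1$ if $\tau_0$ is negative enough. We iterate the claim. The changes of time, of $b$ and of the maps are bounded by geometric series. In the limit we get a comparison on $\cP_L$ with $h=0$. Time slices of Ricci flows are real analytic \cite{Kot}, and ours are complete and simply connected. So the local isometries extend to global ones, and forward uniqueness \cite{CZ} shows that the flows are isometric.
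\end{proof}

\subsection{Blowdown analysis}

\begin{prop}\label{tame}
Let $g_i$ be cylindrical $\kappa$-solutions, and let $P_i$ be points with $R(P_i)|\Q(g_i)|^2\to0$. Then every curvature-normalized limit at $P_i$ is a model. In particular, every cylindrical $\kappa$-solution is tame.
\end{prop}

\begin{proof}
If such a limit contains a $\delta_0$-neck, then it is cylindrical by \eqref{neck}, has $\Q=0$ by Theorem \ref{BLthm}(b), and is a model by Proposition \ref{unique}(I).

Suppose that it contains none. Then the distance from $P_i$ to the set $\mathcal Z_i$ of centers of $\delta_0/2$-necks tends to infinity. Choose $D$ so that every point of a model is within distance $D$ of the center of a $\delta_0/4$-neck. By Lemma \ref{rho}(5) there are points $P_i'$ at distance $2D$ from $\mathcal Z_i$, with $R(P_i')\le CR(P_i)$. A limit at $P_i'$ contains a $\delta_0$-neck, so it is a model. This contradicts the choice of $D$.
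\end{proof}

Thus the tameness hypothesis in Proposition \ref{unique}(II) always holds.

\section{Splitting and the soliton equation}\label{s:split}

In this section we treat the vanishing entries of $\Q$. Let $g$ be a cylindrical $\kappa$-solution with a chart.

\begin{lem}\label{liouville}
There are $N$ and $L$ with the following property. If $\Box_Lh=0$, $|h|\le C\sqrt R$ everywhere, and $|h|=O(e^{\tau/2}|\tau|^{-N})$ on $\cP_L$, then $h$ is a constant multiple of $\Ric$.
\end{lem}

\begin{proof}
Let $w=e^{\tau/2}|\tau|^{-N}$ and $\tau_0\le-4N$. The tensor $\Ric$ satisfies the hypotheses for $t\le t_0$. After subtracting a multiple of it, we have $u_0(\tau_0)=0$. Put
\[
\Lambda=\sup_{\cP_L}\frac{|h|}w,\qquad W=(R\rho^2)^E\big(\Lambda w(-2\log\rho)+\varepsilon/\rho\big).
\]
By Lemma \ref{rho}(1), $\sup_\cM|h|/W$ is finite. By Corollary \ref{semi}(a) and Lemma \ref{rho}, the values of $|h|/W$ outside $\cP_L$ are at most half of this supremum, for a large $L$ independent of $N$. Letting $\varepsilon\to0$, we get $|h|\le C\Lambda(R\rho^2)^Ew(\tau)$ on $\cM$.

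Hence \eqref{ode} holds with $\Lambda w$ in place of $w$. Integrating from $-\infty$ gives $|u_1|\le C\Lambda w/N$. Integrating backward from $\tau_0$ gives $|u_0|\le C\Lambda w/|\tau_0|$. Suppose that $\Lambda>0$ for a sequence of such tensors with $N,|\tau_0|\to\infty$. We normalize at points where $\Lambda$ is almost attained. The limit is a nonzero solution on the cylinder with $|h|\le Ce^{\tau/2}(1+|y|)^{C}$ and $u_0=u_1=0$. This contradicts Lemma \ref{cyl}. So $\Lambda=0$ for large $N$ and $|\tau_0|$, and then $h=0$.
\end{proof}

\begin{prop}\label{split}
Suppose that $\Q=(0,\dots,0,\Q')$ has exactly $l$ vanishing entries, where $0<l<k$. Then $g$ is $\R^l\times\cO_{\Q'}$, or the product of $\R^{l-1}$ with a flying wing.
\end{prop}

\begin{proof}
Take $J$ large, and let $\Phi$ be the comparison \eqref{close} from $g$ to $\R^l\times\cO_{\Q'}$. Let $\xi$ be the pullback of one of the $l$ Euclidean coordinates. Let $\zeta$ cut off between half and all of the radius in \eqref{close}, and put $X_0=\nabla(\zeta\xi)$. This field is bounded. Where $\zeta=1$ it satisfies $r|\nabla X_0|+r^2|\Box X_0|\le C|\tau|^{-J}$, and elsewhere $|\Box X_0|\le C|\tau|/|t|$.

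Let $X^s$ be the bounded solution of $\Box X^s=0$ which equals $X_0$ at time $s$. It is a gradient field, and $|X^s|\le C$. A conjugate heat kernel measure based in $\cP_{2L}$ is centered within $C\sqrt{|t|}$ of $q$. By Gaussian concentration \cite{Bam}, it gives mass at most $|\tau|^{-cJ^2}$ to $\{\zeta\ne1\}$. Duhamel's formula now yields $|X^s-X_0|\le C|\tau|^{1-J}$ on $\cP_{2L}$.

Let $X$ be a limit as $s\to-\infty$. By interior estimates, $h=\Lie_Xg$ satisfies the hypotheses of Lemma \ref{liouville}. So $\nabla X$ is a constant multiple of $\Ric$. The $l$ fields obtained in this way are asymptotically orthonormal, hence linearly independent. At least $l-1$ independent combinations of them are parallel.

If $g$ splits off $\R^l$, the other factor has invariant $\Q'$, and is $\cO_{\Q'}$ by Proposition \ref{unique}(II). Otherwise $g$ is the product of $\R^{l-1}$ with a factor of positive Ricci curvature, and the remaining field makes this factor a steady gradient soliton.
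\end{proof}

\begin{lem}[geometry of flying wings]\label{wing}
Let $g$ be a flying wing with $\Ric=\nabla^2f$, $X=\nabla f$ and $\Q=(0,\Q')$. Then $f$ is proper with a unique critical point $o$, and
\[
R+|X|^2=\vv^2,\qquad R\le C\big(1+d(o,\cdot)\big)^{-1/2}.
\]
For large $J$, the comparison \eqref{close} with $\R\times\cO_{\Q'}$ can be chosen to take $X$ to $\vv\partial_1+O(|\tau|^{1-J})$ on each $\cP_L$.
\end{lem}

\begin{proof}
As there are no parallel fields, the field constructed above is a nonzero multiple of $X$. Let $\Sigma_t$ be the component through $q$ of the level set of $f$ at time $t$. Near $q$, it agrees with $\cO_{\Q'}$ up to $O(|\tau|^{-2})$ in rescaled $C^2$. It is complete and convex, so it has $\sec\ge0$. The proof of Lemma \ref{diam} therefore gives $\operatorname{diam}\Sigma_t\le C|\tau|\sqrt{|t|}$, and $R\le C\tau^2/|t|$ on $\Sigma_t$.

If $f$ had no critical point, both sides of $\Sigma_t$ would be noncompact. This is impossible since $\Ric>0$. So the strictly convex function $f$ has a unique minimum $o$ and is proper. As level sets of the soliton, the $\Sigma_t$ sweep out its end, and they lie within distance $C|t|$ of $o$. This proves the decay of $R$. The constant $R+|X|^2$ equals $R(o)=\vv^2$. The last assertion follows, after reflecting the line if necessary.
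\end{proof}

In particular, a flying wing is diffeomorphic to $\R^n$, and its pointed limits are models or the wing itself. Also $R\to0$ backward along every worldline except that of $o$. The sets $\{R<\eta\}$ are connected, because $R$ decreases along $X$. These are the facts used in Lemma \ref{improve}.

\section{Uniqueness and existence of flying wings}\label{s:wing}

In this section we prove Lemma \ref{rigid} for flying wings and then classify them. The compact cores of two wings need not be close, so linear theory alone does not suffice. We slide one wing over the other.

\subsection{Asymptotic rigidity}\label{s:slide}

\begin{lem}[comparison principle, cf. \cite{LT,LW}]\label{lip}
Let $g'$ be a $\kappa$-solution. Let $\hat g(t)$, $t\in[t_2,t_1]$, be complete metrics of bounded geometry with $\partial_t\hat g\ge-2\Ric(\hat g)+\Lie_Y\hat g$, where $Y$, $\partial_t\hat g$ and their derivatives are bounded. Then every smooth $1$-Lipschitz map from $\hat g(t_2)$ to $g'(t_2)$ extends to a solution of $\partial_t\psi=\Delta_{\hat g,g'}\psi+d\psi(Y)$ on $[t_2,t_1]$, and $\psi_t^*g'\le\hat g$.
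\end{lem}

\begin{proof}
Pulling back by diffeomorphisms, we may assume that $Y=0$. Suppose that $S=\hat g-\psi^*g'\ge0$ has a null vector $v$. Let $v'=d\psi(v)$, and let $e_i$ be an orthonormal basis. The Bochner formula gives
\[
(\partial_t-\Delta)S(v,v)\ge2\Ric'(v',v')-2\sum_i\Rm'(v',d\psi(e_i),v',d\psi(e_i)).
\]
The right side is nonnegative, since $\sec'\ge0$ and the singular values of $d\psi$ are at most $1$. So the tensor maximum principle preserves $S\ge0$. This gradient bound allows the short time solution to be continued.
\end{proof}

If $\beta$ is a small symmetric tensor on a $\kappa$-solution $g$, and $\hat g=g+\beta$, $Y=Z(\beta)$, then
\begin{equation}\label{super}
\partial_t\hat g+2\Ric(\hat g)-\Lie_Y\hat g\ge\Box_L\beta-CR|\beta|_2^2\,g .
\end{equation}

\begin{proof}[Proof of Lemma \ref{rigid} for flying wings $g,g'$]
Near infinity $\phi_t$ is a local diffeomorphism, and it is proper since it almost preserves $R$. Hence it is a diffeomorphism between the ends, and its inverse satisfies the same type of bounds. By \eqref{world} and Lemma \ref{wing}, $\phi_\infty(x)=\lim_{s\to-\infty}\phi_s(x)$ exists for $x\ne o$.

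Let $\mathbf S(s,\varepsilon,p)$ be the following statement: there is $c>0$ such that for every $t\le t_1$ there is a map $\psi:M\to M'$ with
\[
\psi=\phi_t\ \text{ on }\{R(\cdot,t)\le c\},\qquad\psi^*g'(t)\le\big(1+\varepsilon R(\cdot,t-s)^p\big)\,g(t-s).
\]

\emph{Step 1: for every $\varepsilon>0$, $\mathbf S(s,\varepsilon,\frac54)$ holds for large $s$.} We have $g'(t)\le g'(t-s)$. So $\phi_{t-s}$ satisfies the inequality outside a fixed core $\{R(\cdot,t-s)\ge c_0\}$. Extend it over the core, with bounded Lipschitz constant for $g'(t-s)$ and with image in a bounded ball about the tip $o'$. Worldlines in this ball converge to $o'$, where $\Ric'>0$. Hence $g'(t)\le Ce^{-s/C}g'(t-s)$ on it, and the inequality holds on the core for large $s$. Far out, $\phi_{t-s}$ and $\phi_t$ differ by $O(R^E)$ in $C^1$, and we interpolate between them.

\emph{Step 2: sliding.} We claim that there are $C$ and $\varepsilon_0$ such that, for $\varepsilon\le\varepsilon_0$,
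\[
\mathbf S(s,\varepsilon,p)\ \Longrightarrow\ \mathbf S(s-\delta,C\varepsilon^2,p')
\]
in each of the following two situations:
\begin{itemize}
\item $p=p'=\frac54$ and $0\le\delta\le\min(\varepsilon,s)$;
\item $s=\delta=0$ and $p'=\min(2p,E-1)$, where $p$ is one of the finitely many exponents obtained in this way from $\frac54$.
\end{itemize}

In this step, curvatures and barriers refer to $\check g(t)=g(t-s+\delta)$. Let $\psi$ be the given map at a time $t_2$. Then
\[
\psi^*g'\le\check g+2\delta\Ric+C\varepsilon B_p
\]
everywhere. Outside a compact set we also have $\psi^*g'\le\check g+\varepsilon^2B_{p'}$, because $p'<E$. Let $\zeta$ be a cutoff function of $R$, equal to $1$ on that compact set, with bounded scale invariant derivatives. Solve
\[
\Box_L\beta_0=0,\qquad\beta_0(t_2)=\zeta\,(2\delta\Ric+C\varepsilon B_p).
\]
By the maximum principle, $0\le\beta_0\le2\delta\Ric+C\varepsilon B_p$ for all later times. In both situations, parabolic estimates then give $|\beta_0|_2^2\le C\varepsilon^2R^{p'}$. By \eqref{super}, Lemma \ref{lip} applies to
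\[
\hat g=\check g+\beta_0+C'\varepsilon^2B_{p'},
\]
if $C'$ is large and $\varepsilon_0$ is small. We obtain maps $\psi_t$ with $\psi_t^*g'\le\hat g$.

Since $\beta_0(t_2)$ has compact support, $\beta_0$ stays below a multiple of $B_E$. By Corollary \ref{semi}(a), it tends to zero on each set $\{R\ge c'\}$ as $t-t_2\to\infty$. Hence $\beta_0\le\varepsilon^2R^{p'}\check g$ at some time $t_2+T$, with $T\ge 1$.

On $[t_2,t_2+T]$ the maps $\phi_t$ solve the equation of $\psi_t$ near infinity, up to an error $O(R^{p'+1/4})$. Indeed, this error is $O(R^{3/2})$ in the first situation and $O(R^{p'+1/2})$ in the second. Both maps have bounded gradient, and they agree near infinity at time $t_2$. So a smooth truncation $\vartheta$ of $d^2(\psi_t,\phi_t)$ satisfies $(\partial_t-\Delta-Y\cdot\nabla)\vartheta\le C\vartheta+O(R^{2p'+1/2})$. The maximum principle and interior estimates at unit scale give
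\begin{equation}\label{tail}
\psi_t-\phi_t=O(R^{p'+1/4})\quad\text{in $C^1$ near infinity.}
\end{equation}
We can therefore change $\psi_{t_2+T}$ into $\phi_{t_2+T}$ far out, at a cost below $\varepsilon^2R^{p'}$. All time slices of a steady soliton are isometric, so $T$ and the other constants are independent of $t_2$. This proves the claim.

\emph{Step 3: volume.} We may assume $C\varepsilon_0\le\frac12$. We apply the first form of Step 2 with $\varepsilon=\varepsilon_0$ until $s=0$, and then the second form repeatedly. Thus $\mathbf S(0,\varepsilon,E-1)$ holds for all $\varepsilon>0$. By Lemma \ref{wing}, $R^{E-1}=R^{2n+1}$ is integrable. By Stokes' theorem, the number
\[
\mathfrak m(t)=\int_M\big(dV_{g(t)}-\psi^*dV_{g'(t)}\big)
\]
is the same for all Lipschitz maps $\psi$ with $\psi-\phi_t=O(R^{E-1})$ at infinity. The statement $\mathbf S(0,\varepsilon,E-1)$ gives $\mathfrak m(t)\ge-C\varepsilon$, so $\mathfrak m(t)\geq0$. Exchanging $g$ and $g'$ reverses the sign of $\mathfrak m$. Hence $\mathfrak m(t)=0$.

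\emph{Step 4: conclusion.} Apply Lemma \ref{lip} on $[t_2,t_1]$ to $\hat g=g+\varepsilon B_{E-1}$ and to the map given by $\mathbf S(0,\varepsilon,E-1)$. Let $h=\psi_t^*g'-\hat g\le0$. By \eqref{tail} and Step 3,
\[
\int|h|\,dV_{\hat g}\le C\int\big(dV_{\hat g}-\psi_t^*dV_{g'}\big)\le C\varepsilon .
\]
For $t\ge t_2+1$ the derivatives of $\psi_t$ are uniformly bounded. So $\sup|h|\to0$ as $\varepsilon\to0$, and $\psi_t$ is a diffeomorphism. Then $h$ solves the Ricci--DeTurck perturbation equation with a source term $O(\varepsilon R^E)$. Local $L^1$ to $C^1$ estimates give
\[
|\partial_t\psi|\le C\varepsilon\min(r,\sqrt{t-t_2})^{-n-1}\qquad\text{for }t\ge t_2+2 .
\]

Fix $x\ne o$. Since $r(x,t)\ge c|t|^{1/4}$ for $t\ll0$ and $n\ge4$, the integral of the right side along the worldline is at most $C(x)\varepsilon$. By \eqref{tail}, the distance between $\psi_{t_2+2}(x)$ and $\phi_{t_2+2}(x)$ tends to zero as $t_2\to-\infty$. So \eqref{world} gives, for each fixed $t$,
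\[
\limsup_{t_2\to-\infty}d_{g'(t)}\big(\psi_t(x),\phi_\infty(x)\big)\le C(x)\varepsilon .
\]
Letting $\varepsilon\to0$, we see that $\phi_\infty$ is a limit of diffeomorphisms whose bi-Lipschitz constants tend to $1$. It therefore extends to an isometry from $g(t)$ to $g'(t)$, for every $t$.
\end{proof}

\subsection{Uniqueness}\label{s:wuniq}

\begin{prop}\label{wuniq}
Two flying wings with the same $\Q$ and the same speed are isometric.
\end{prop}

\begin{proof}
Let $\Q=(0,\Q')$. As a chart for $g$ we use the product chart of $\R\times\cO_{\Q'}$, followed by the inverse of the comparison in Lemma \ref{wing}. Passing through $\R\times\cO_{\Q'}$ also gives an initial comparison $\Phi_0$ with $|\Phi_0|_4\le|\tau|^{-N}$ and $\Phi_0^*X'-X\to0$ on $\cP_L$ as $\tau\to-\infty$. The latter property survives changes of size $O(|\tau|w)$.

We repeat the proof of Proposition \ref{unique}(II), using case (C) of Proposition \ref{extend}. The only difference is that translations do not remove the coefficient of $y_1$ in Step 2. Hence the limit in Step 4 has $u=\gamma e^{\tau/2}y_1$ for some constant $\gamma$. We must show that $\gamma=0$.

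The fields $X$ and $X'$ do not depend on time. So $U=\Phi^*X'-X$ satisfies $\partial_tU=[V,\Phi^*X']$. Integrating along worldlines from $-\infty$, we get $|U|\le C|\tau|w/N$ on $\cP_L$. Both solitons satisfy $XR=-\Delta R-2|\Ric|^2$. Subtracting these identities, and using $|\nabla R'|\le C|t|^{-3/2}|\tau|^{-1}$, we find
\[
|t|^{3/2}\,\big|X(\Phi^*R'-R)\big|\le Ce^{\tau/2}w+\frac{C|U|}{|\tau|}=o(w)\qquad\text{on }\cP_L .
\]
Since $X\to\vv\partial_1$, the linearized scalar curvature of the limit is independent of $y_1$. Pure gauge solutions do not change the scalar curvature of the cylinder. By Lemma \ref{cyl}, the linearized scalar curvature is therefore $-Ru$. Thus $\gamma=0$.
\end{proof}

\subsection{Existence}

\begin{prop}\label{exist}
For every $\Q=(0,\Q')$ with $\Q'_1>0$ and every $\vv>0$, there is a flying wing with these invariants.
\end{prop}

\begin{proof}
Consider the ovals with invariant $(1/i,\Q')$. By Lemma \ref{diam}, there are times $t_i$ at which their maximal scalar curvature is $\vv^2$. Any nonflat pointed limit at these times, without rescaling, is a $\kappa$-solution. Its asymptotic soliton is a model by Proposition \ref{tame}, so it is cylindrical, and its invariant is $\Q$. By Proposition \ref{split} it is $\R\times\cO_{\Q'}$ or a flying wing. It suffices to exclude the product as a limit at points of maximal curvature.

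Suppose that it occurs. By the implicit function theorem, the $i$-th oval then contains a cross section $\Sigma_i$ of constant mean curvature and bounded area. It separates $S^n$. Consider the side toward which its mean curvature vector points, or either side if it is minimal. There the parallel hypersurfaces have no larger area, because $\Ric\ge0$. Let $x_i$ be the point on this side farthest from $\Sigma_i$. Its distance from $\Sigma_i$ tends to infinity. So a limit at $x_i$ has at most linear volume growth, and in particular it is not flat.

This limit is not a flying wing. Indeed, a wing is noncollapsed and has $R\to0$ at infinity, so its volume growth is superlinear. Nor is it $\R\times\cO_{\Q'}$, since the cross section through $x_i$ would separate, and points beyond it would be farther from $\Sigma_i$. This is a contradiction.
\end{proof}

\section{Proof of the main theorems}\label{s:end}

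\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{ovals}]
If $\Q=0$, the solution is a model by Theorem \ref{BLthm}(a), and there is exactly one model for each $\vv\ge0$. If $\Q_1>0$, then $\vv=0$ by Lemma \ref{diam}, and the solution is $\cO_\Q$ by Propositions \ref{unique}(II) and \ref{tame}.

In the remaining case we apply Proposition \ref{split}. The product $\R^l\times\cO_{\Q'}$ has $\vv=0$. The products with flying wings have $\vv>0$, and there is exactly one for each such $\vv$, by Propositions \ref{wuniq} and \ref{exist}. The only compact solutions in this list are the $\cO_\Q$, which gives the corollary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
Let $M^4$ be simply connected. If the flow is reducible, it is on the list by the classification in dimensions two and three \cite{Per,Bre,BDS}. If it is irreducible and K\"ahler, it is $\mathbb{CP}^2$ by \cite{DZ,Li}. Otherwise it has positive curvature operator \cite{Ham}, and $M$ is diffeomorphic to $S^4$ or $\R^4$. The asymptotic soliton is locally symmetric \cite{MW}. If it is compact, it is the round $S^4$, and the flow is round by the pinching estimate of \cite{Ham}. If not, it is a finite quotient of $\R^2\times S^2$ or $\R\times S^3$. We show that the quotient is trivial.

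A nontrivial quotient of $\R^2\times S^2$ contains a projective plane with flat normal bundle. This would embed in $S^4$ with normal Euler number zero, which is impossible \cite{Mas}.

In the case of $\R\times S^3$, the manifold contains long, almost round tubes over a space form $S^3/\Gamma$. Let $\Sigma$ be a cross section of constant mean curvature, and let $\Omega$ be a weakly mean convex side of it. Since $\Ric>0$, $\Omega$ is compact and $\pi_1(\Sigma)\to\pi_1(\Omega)$ is onto \cite{Kas,Law}. The double of $\Omega$ is orientable and has finite fundamental group. After making the tube exactly round near $\Sigma$, it has positive isotropic curvature. By \cite{MM} and the Lefschetz fixed point theorem, it is a homotopy sphere. Its retract $\Omega$ is then contractible. So $\Sigma$ is a homology sphere with vanishing Rokhlin invariant, and $\Gamma$ is trivial. The one remaining quotient, $(\R\times S^3)/\mathbb Z_2$, is not orientable.

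Hence the flow is cylindrical with $k=1$ or $k=2$, and Theorem \ref{main} applies. For $k=1$ there is a single oval up to scaling, which must be Perelman's. For $k=2$ the scale invariant parameters are $\vv\Q_2$ for wings and $\Q_1/\Q_2$ for ovals. The $SO(3)$-invariant metrics $\cO_\Q$ are warped products with round fibers, so they are $O(3)$-invariant.
\end{proof}

\appendix
\section{Local estimates for comparisons}\label{s:app}

Both lemmas are scale invariant, so we take $r=1$ at the point under consideration.

\begin{lem}\label{jet}
Let $|\Psi|_a,|\tilde\Psi|_a\le\varepsilon$ on $B(P,A+1)$, where $a\ge2$ and $\varepsilon\le\varepsilon(A,a)$. Suppose that the spatial $1$-jets of the two maps are $\varepsilon$-close at one point of $B(P,A)$, or that $\dd(\Psi,\tilde\Psi)\le\varepsilon$ on a ball of definite radius in $B(P,A)$. Then $\tilde\Psi=\Psi\circ\exp X$ on $B(P,A)$, with
\[
|X|_a+|\nabla X|_a+|\partial_tX|_a\le C(A,a)\,\varepsilon .
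\]
\end{lem}

\begin{proof}
Locally, consider the map $\psi_t^{-1}\circ\tilde\psi_t$. The transformation law of the Christoffel symbols expresses its second spatial derivatives through its $1$-jet and the $1$-jets of $h$ and $\tilde h$. Its time derivative is expressed through $V$ and $\tilde V$. Thus the $1$-jet of $X$ solves an ordinary differential equation along every curve, with inhomogeneous term $O(\varepsilon)$. Under the second hypothesis, interpolation shows that this jet is $O(\varepsilon)$ at some point. Gronwall's inequality and differentiation of the equations give the result.
\end{proof}

\begin{lem}[smoothing]\label{smooth}
For all $a$ and $K$ there are $\eta,C$ with the following property. Let $W>0$ vary by a factor at most $K$ on unit balls. Suppose that $W\le\eta$ on a set $\mathcal S$, and that $\ee(\Phi)\le W$ within distance $2$ of $\mathcal S$. Then there is a comparison $\Psi$ near $\mathcal S$ with $|\Psi|_a+\dd(\Psi,\Phi)\le CW$.
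\end{lem}

\begin{proof}
Near each point take a comparison $\Psi_0$ as in the definition of the defect. On a parabolic cylinder of small fixed size, solve the harmonic map heat flow with initial and boundary values $\Psi_0$. Writing the solution as $\Psi_0\circ\exp X$, we get a semilinear parabolic system for $X$, with zero data and source $O(W)$. For small $\eta$ it has a solution of size $O(W)$ in spatial $C^{1,\alpha}$.

The new tensor $h$ is $O(W)$ and solves the Ricci--DeTurck perturbation equation, and the new $V$ is its DeTurck field. By interior estimates, all derivatives of $h$ and $V$ are $O(W)$ on a smaller cylinder. On overlaps these local maps are $O(W)$-close, since each is close to $\Phi$. By Lemma \ref{jet}, their derivatives are $O(W)$-close as well. We glue them by the center of mass in $(M',g'(t))$, using a partition of unity with bounded multiplicity and bounded derivatives.
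\end{proof}

\end{document}
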